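\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Expanding embeddings and the sponge problem in the plane}
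\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An embedding is expanding if it does not decrease the length of any
tangent vector. We show that every open planar set of finite area $A$
has a smooth expanding embedding into a disc of radius $C\sqrt A$, where
$C$ is an absolute constant. This solves Guth's sponge problem in
dimension two. It follows that every $N$-vertex subgraph of the square
lattice is a minor of a square grid with $O(N)$ vertices.
\end{abstract}

\maketitle

\section{Introduction}

A smooth embedding $f$ of an open set $U\subset\R^n$ into $\R^n$ is
\emph{expanding} if $|Df(x)v|\ge|v|$ for all $x\in U$ and $v\in\R^n$.
Such a map cannot decrease volume. It can decrease diameter, as happens
when a sponge is squeezed and its holes close up, and it is a basic
problem in quantitative topology to decide how far this can go. Several
results point to volume as the only obstruction:
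\begin{itemize}
\item bounded open sets of small volume can be swept out by small
cycles, by Guth's width-volume inequality \cite{Guth1},
\item bounded Jordan measurable open planar sets of small area have
expanding embeddings into an infinite strip of unit width, by a theorem
of Glynn-Adey \cite{GA},
\item the area of an arbitrary small subset of a square can be increased
by a bi-Lipschitz self-map of the square, by work of
Basu--Sidoravicius--Sly \cite{BSS} and Fischer--Kneuss \cite{FK}.
\end{itemize}
In the opposite direction, every set of unit volume has a $1$-Lipschitz
map onto a cube of definite size. This is due to Matou\v sek \cite{Mat}
in the plane and to G\'asp\'ar \cite{Gas} in general. None of these
results answers the following question, known as the \emph{sponge
problem}; see \cite{Guth2} and \cite{GA}.

\begin{question}[Guth]\label{Q}
Is there a constant $\eps_n>0$ such that every open subset of $\R^n$ of
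volume at most $\eps_n$ has an expanding embedding into the unit ball?
\end{question}

To our knowledge the question has been open for every $n\ge2$, and the
closest earlier result is the embedding into a strip quoted above. In
this paper we answer it for $n=2$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every nonempty open set
$U\subset\R^2$ of finite area $|U|$ has a smooth expanding embedding
into a disc of radius $C|U|^{1/2}$.
\end{theorem}

The radius is optimal up to the value of $C$. The set may be unbounded,
dense or infinitely connected. We use planarity in an essential way in
Lemma \ref{bend}, and we do not settle Question \ref{Q} for $n\ge3$.

The difficulty is visible in the carpets $S_\ba$ studied by Mackay,
Tyson and Wildrick \cite{MTW}. Here $\ba=(a_j)$ is a sequence of
reciprocals of odd integers greater than one. At stage $j$ each
remaining square is divided into subsquares of relative side $a_j$, and
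the central one is removed. The carpet has area $\prod(1-a_j^2)$, so for
$\ba\notin\ell^2$ it has neighborhoods of arbitrarily small area. One
may try to squeeze such a neighborhood by cutting it into pieces,
squeezing each piece, and reconnecting the pieces by thin strips. The
strips cost some area at each generation. When the $a_j$ are small,
however, an unbounded number of generations pass before the density
changes by a factor of two, and these costs cannot be summed.

Our approach resembles that of \cite{MTW}, which is to bend a family of curves
around an obstacle at a small multiplicative cost, and to repeat this on
all scales with costs which are \emph{quadratic}, so that their product
is controlled by area. There the cost is a factor $1+Ca_j^2$ in a
modulus estimate; a related construction is due to Bishop \cite{Bis}.
Here the curves form the connecting strips, and the obstacles are the
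squeezed pieces. Each bending is paid for by the square of a relative
change in density. Over a range of scales where the density hardly
changes we make no cuts, and use instead a single compression map which
is close to affine.

Theorem \ref{main} has the following consequences.

\begin{corollary}\label{corA}
A compact set $K\subset\R^2$ has area zero if and only if, for each
$r>0$, some neighborhood of $K$ has an expanding embedding into a disc
of radius $r$. The carpet $S_\ba$ has this property if and only if
$\ba\notin\ell^2$.
\end{corollary}

\begin{corollary}\label{corB}
Every subgraph of the lattice $\Z^2$ with $N\ge1$ vertices is a minor of
the $k\times k$ grid for some $k\le C\sqrt N$, where $C$ is an absolute
constant.
\end{corollary}

Our proof borrows from several sources. The recursive division of a
rectangle into rectangles of prescribed areas and bounded aspect ratio,
with room left for wires, comes from the circuit layouts of Leiserson
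\cite{Lei} and Valiant \cite{Val}. The bookkeeping by a concave function
of the density is an instance of the Bellman function method. The
analytic tools are credited where they are used.

\subsection{Outline of the paper}
Section \ref{sec:prelim} describes the pieces into which the source and
the target are cut. In section \ref{sec:mass} we choose a dyadic grid
whose edges meet $U$ in sets of controlled length. Section
\ref{sec:subdiv} contains the main estimate, which assigns a region of
the target to each piece. In section \ref{sec:embed} we join the pieces
and prove Theorem \ref{main}; the construction of the compression map is
postponed to the end of that section. Corollaries \ref{corA} and
\ref{corB} are proved in section \ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and notation}
We fix a nonempty open set $U\subset\R^2$ of finite area. We write $|X|$
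for area, $\cH^1$ for length, $\ell(Q)$ for the side of a closed square
$Q$, and $|Df|$ for the operator norm. The letters $c,C$ and the symbols
$\lesssim,\asymp$ refer to positive absolute constants. A continuous map
is \emph{PL} if it is affine on the simplices of a locally finite
triangulation of its domain. Bounds on its derivative are understood on
each simplex.

A \emph{polygon} is a closed topological disc in $\R^2\cup\{\infty\}$
whose boundary is locally a finite union of segments, except possibly at
$\infty$. For a polygon $P$ we put
\[
w(P)=\cH^1(U\cap\partial P).
\]

\subsection{Smoothing}
The next lemma allows us to work with PL maps. It is of a standard kind;
compare \cite{MP}.

\begin{lemma}\label{smooth}
Let $g:V\to U$ be a PL homeomorphism of open planar sets with
$|Dg|\le1$. Then there is a smooth diffeomorphism $\hat g:V\to U$ with
$|D\hat g|\lesssim1$.
\end{lemma}

\begin{proof}
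Working on each component, we may assume that $g$ preserves orientation.
Choose a locally finite family of small disjoint discs about the
vertices. In one of them, of radius $r_0$, we have after translations
$g(re^{it})=rR(t)e^{i\Theta(t)}$. Here $R$ and $\Theta$ are piecewise
smooth, and $R$ and $\Theta'$ are bounded away from zero. Replace $g$
there by
\[
r\chi(r)R(t)^{\lambda(r)}\exp\bigl(it+i\lambda(r)(\Theta(t)-t)\bigr).
\]
The functions $\chi,\lambda$ are smooth and nondecreasing. We take
$\lambda=0$ near $0$ and $\lambda=1$ for $r\ge r_0/2$. We take
$\chi=\chi_0>0$ for $r\le r_0/2$, $\chi=1$ near $r_0$, and
$r\chi'\lesssim1$. In logarithmic polar coordinates the derivative is
triangular with positive diagonal, up to an error which tends to zero
with $\sup r\lambda'$. Thus the Jacobian is positive if $\lambda$ varies
slowly enough. If $\chi_0$ is then chosen small, the derivative is
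bounded by an absolute constant. By degree, the new map is a
homeomorphism of the disc onto the same image.

Near any point, the derivatives of the modified map are close to a
segment joining two matrices which have positive determinant and differ
by a matrix of rank at most one. The determinant is affine, hence
positive, on this segment. Mollify at a smooth positive variable radius
which, together with its gradient, is locally sufficiently small. The
result is a proper map $V\to U$ of degree one with positive Jacobian,
hence a diffeomorphism, and its derivative is $\lesssim1$.
\end{proof}

\subsection{Dyadic grids and chains}
A \emph{dyadic grid} is a sequence of lattice tilings $\cD_k$, $k\in\Z$,
of the plane by squares of side $2^{-k}$, such that each square of
$\cD_k$ is the union of four \emph{children} in $\cD_{k+1}$, and each
bounded set lies in some square.

Hilbert's space-filling curve orders the subsquares of each generation
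of a given square. Consecutive squares share a side, children inherit
the order of their parents, and the first and last squares lie at
corners. A square carries eight such orders, related by symmetries, and
each restricts to such an order on every dyadic subsquare. By a diagonal
argument we choose these orders consistently on all squares of the grid.
Each $\cD_k$ is then ordered like $\Z$.

A \emph{chain} $\cC$ is a finite or one-sided infinite sequence of
nonoverlapping dyadic squares whose descendants in some $\cD_k$ form, in
order, an interval of $\cD_k$. We write $P_\cC$ for its union (with
$\infty$ added if it is unbounded), and $\ell(\cC)$ for the smallest
side of a member.

\begin{lemma}\label{chains}
The set $P_\cC$ is a polygon. If $\cC$ is divided into two subchains,
their polygons meet in a crosscut of $P_\cC$. At most six of the maximal
dyadic squares in $P_\cC$ have any given size.
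\end{lemma}

\begin{proof}
The squares of an interval of $\cD_k$ are connected through their sides.
So are the squares of its complement: if the interval is finite, both
complementary half-lines reach the exterior of a large square containing
it. Hence $\partial P_\cC$ is a simple closed curve in
$\R^2\cup\{\infty\}$. If two nonoverlapping polygons have a disc as
their union, their intersection is connected by the Mayer--Vietoris
sequence, so it is a crosscut. Finally, the squares of one generation
contained in $P_\cC$ form an interval, and only the first three and the
last three can be maximal.
\end{proof}

\subsection{Cells}
Put $M=10^6$. A \emph{cell} is a bounded polygon $\Omega$ with the
following two properties. Its boundary consists of four arcs which are
alternately graphs over the first and the second coordinate axis, with
slopes at most $\eps_0$. Its axis-parallel bounding box has aspect ratio
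at most $M$. Here $\eps_0>0$ is a small absolute constant, fixed in the
next lemma. The \emph{center} of $\Omega$ is the center of the box, and
$\Omega^\tau$ is the image of $\Omega$ under dilation by $1-\tau$ about
its center. A \emph{cut} divides a cell into two cells along an
axis-parallel segment.

\begin{lemma}\label{cells}
If $\eps_0$ is small enough, every cell $\Omega$ has the following
properties.
\begin{enumerate}
\item[(i)] It is star-shaped about its center. Its perimeter, and the
distance from its center to the line containing any edge, are
$\asymp|\Omega|^{1/2}$.
\item[(ii)] If $t_1,t_2\ge10^{-5}$ have sum $1$, one cut divides $\Omega$
into cells of areas $t_i|\Omega|$.
\item[(iii)] If $t_1,\dots,t_{64}\in[0.9/64,1.1/64]$ have sum $1$, six
rounds of cuts, corresponding to repeated halving of the list
$1,\dots,64$, divide $\Omega$ into cells $\Omega_i$ of areas
$t_i|\Omega|$. There is a fixed set $J\subset\{2,\dots,63\}$ of $28$
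indices for which $\Omega_i$ is a rectangle of aspect ratio at most
$M/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\Omega$ is a rectangle, with ratio of width to
height $a\in[1,M]$. Part (i) is clear. For (ii) cut vertically; the new
ratios lie in $[10^{-5},(1-10^{-5})M]$. For (iii) make four rounds of
vertical cuts and then two rounds of horizontal cuts, obtaining $16$
columns of four rectangles each. All new ratios lie in $[1/18,0.55M]$,
and the final ones lie in $[0.18a,0.34a]$. Let $J$ index the two middle
rectangles in each of the $14$ inner columns.

For a general cell, each boundary arc is within
$O(\eps_0|\Omega|^{1/2})$ of a side of the box. Make the cuts in the
same order. All widths and heights change by factors $1+O(\eps_0)$, and
the cells indexed by $J$ are bounded by cuts only. The assertions follow
for small $\eps_0$.
\end{proof}

\section{Definition and basic properties of the mass}\label{sec:mass}

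An edge of a square can lie in $U$ although $U$ has very small density
in the square. We correct this by choosing the grid well and enlarging
$U$.

\begin{proposition}\label{grid}
There are a dyadic grid and a measurable set $E\supset U$ with
$|E|\lesssim|U|$ such that every dyadic square $Q$ satisfies
\[
|E\cap Q|>0\quad\text{and}\quad
w(Q)\le4\ell(Q)\Bigl(\frac{|E\cap Q|}{|Q|}\Bigr)^{2/3}.
\]
\end{proposition}

We use a random grid, in the manner of Nazarov, Treil and Volberg
\cite{NTV}. Translate the standard squares of side $2^{-k}$ by
$\sum_{j>k}2^{-j}z_j$, where the $z_j$ are independent and uniform in
$\{0,1\}^2$. Then rotate all generations through one independent uniform
angle. Each generation is uniformly translated, and almost surely we
obtain a dyadic grid. For a bounded Borel function $f$, let
$\omega_kf(x)$ be the mean of $f$ over the boundary of the square of
$\cD_k$ containing $x$. We deduce Proposition \ref{grid} from a maximal
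inequality.

\begin{proposition}\label{maximal}
For every Borel set $F$ of finite area and $0<\lambda\le1/2$,
\[
\E\,\bigl|\{\sup_k\omega_k1_F>\lambda\}\bigr|
\lesssim\lambda^{-1}\log(1/\lambda)\,|F|.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{grid}]
Put $\omega(Q)=w(Q)/(4\ell(Q))\le1$. For $j\ge1$ and
$k\in\Z\cup\{-\infty\}$, let $D_{j,k}$ be the union of the squares
$Q\not\subset U$ of generation at least $k$ with $\omega(Q)>2^{-j}$.
Proposition \ref{maximal} gives
\[
\E\sum_j2^{-3j/2}|D_{j,-\infty}|\lesssim|U|.
\]
If $K\subset U$ is compact, all sufficiently small squares
$Q\not\subset U$ miss $K$. Applying Proposition \ref{maximal} to
$U\setminus K$, we see that $\E|D_{j,k}|\to0$ as $k\to\infty$. By
monotonicity the convergence holds almost surely. Fix a grid for which
it holds for every $j$, and for which the above sum is $\lesssim|U|$.

For each $j$ choose $-\infty=k_0<k_1<\cdots$ with
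$|D_{j,k_i}|\le2^{-i}|D_{j,-\infty}|$. In every square of generation
$k_{i+1}$ contained in $D_{j,k_i}$, select a subset of relative area
$2^{-3(j-1)/2}$. Let $E$ be the union of all the selected sets, of $U$,
and of a dense open set of area at most $|U|$. Then $|E|\lesssim|U|$,
and $E$ has positive area in every square.

The bound on $w(Q)$ is trivial if $Q\subset U$ or $\omega(Q)=0$.
Otherwise $2^{-j}<\omega(Q)\le2^{1-j}$ for some $j$, and the generation
of $Q$ lies in some $[k_i,k_{i+1})$. Then $Q\subset D_{j,k_i}$, so
$|E\cap Q|\ge2^{-3(j-1)/2}|Q|\ge\omega(Q)^{3/2}|Q|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{maximal}]
The argument is of a type familiar for lacunary maximal functions; see
Christ \cite{Chr}. Let $f\in L^1\cap L^\infty$. For a fixed rotation,
the expectation of $\|\omega_kf\|_p^p$ is $\|f*\nu\|_p^p$, where $\nu$
is normalized length on the boundary of a centered square. Normalized
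length on a segment of length $2^{-k}$ and direction $v$ has Fourier
transform $\lesssim\min\{1,2^k/|\xi\cdot v|\}$. The mean square of this
bound over $v$ is $\lesssim2^k/|\xi|$. Hence
\begin{equation}\label{L1L2}
\E\|\omega_kf\|_1\le\|f\|_1,\qquad
\E\|\omega_kf\|_2^2\lesssim2^k\int|\hat f(\xi)|^2\,\frac{d\xi}{|\xi|}.
\end{equation}
In particular, null sets may be ignored.

Take the Calder\'on--Zygmund decomposition of $1_F$ at height
$\lambda/16$ in the standard dyadic squares. The selected squares $S$
have total area at most $16|F|/\lambda$, and $1_F=g+\sum_jb_j$ with
$0\le g\le\lambda/4$. The function $b_j$ is supported on the selected
squares of side $2^{-j}$ and has mean zero on each. Moreover
$\sum\|b_j\|_1\le2|F|$ and $\sum\|b_j\|_2^2\le|F|$. The Poincar\'e
inequality on these squares and duality give
$\||\xi|^{-1}\hat b_j\|_2\lesssim2^{-j}\|b_j\|_2$. By Cauchy--Schwarz,
$\int|\hat b_j|^2|\xi|^{-1}\lesssim2^{-j}\|b_j\|_2^2$. Summing
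\eqref{L1L2} over $k$, we find that $G_s=\sup_k|\omega_kb_{k+s}|$
satisfies
\[
\E\|G_s\|_1\le2|F|,\qquad\E\|G_s\|_2^2\lesssim2^{-s}|F|.
\]
Outside $\bigcup5S$ we have $\omega_kb_j=0$ for $j\le k$, so there
$\sup_k\omega_k1_F\le\lambda/4+\sum_{s\ge1}G_s$. Use the $L^1$ bound for
$s\le s_0$ and the $L^2$ bound for $s>s_0$. The expected measure in
question is then
$\lesssim(s_0\lambda^{-1}+2^{-s_0}\lambda^{-2})|F|$. Take
$s_0=\lceil\log_2(1/\lambda)\rceil$.
\end{proof}

From now on the grid and the set $E$ are fixed. After a rotation the
grid is parallel to the axes. We define the \emph{mass} of a set, the
\emph{density} of a square, and a corresponding quantity for a chain by
\[
m(X)=|E\cap X|,\qquad\theta(Q)=\frac{m(Q)}{|Q|},\qquad
\sigma(\cC)=\frac{m(\cC)}{\ell(\cC)^2},
\]
where $m(\cC)=m(P_\cC)$. Passing to a subchain does not increase
$\sigma$. Proposition \ref{grid} says that
$w(Q)\le4m(Q)^{2/3}\ell(Q)^{-1/3}$. Summing over the maximal squares in
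$P_\cC$ and using Lemma \ref{chains}, we obtain
\begin{equation}\label{wire}
w(P_\cC)\lesssim m(\cC)^{2/3}\ell(\cC)^{-1/3}
=m(\cC)^{1/2}\sigma(\cC)^{1/6}.
\end{equation}

\section{Subdivision of the sponge}\label{sec:subdiv}

In this section we subdivide the source and the target simultaneously.
Each piece of the source receives a cell, and a thin ring along the
boundary of that cell is set aside for bending. We fix the exponents
\[
\beta=\tfrac1{12},\qquad\gamma=\tfrac1{100}.
\]

\subsection{Building block lemmas}

\begin{definition}\label{block}
A \emph{block} is a pair $(P,\Omega)$ consisting of a polygon and a
cell. A \emph{placement} for it is an injective PL map
$U\cap\partial P\to\partial\Omega$ which preserves cyclic order and has
speed at least $1$.

The block \emph{splits} into finitely many blocks $(P_i,\Omega_i)$ if
the $P_i$ tile $P$, and there are $\tau\in(0,\frac12]$ and an
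orientation-preserving homeomorphism $\psi:P\to\Omega^\tau$ such that
\begin{enumerate}
\item[(a)] $w(P)\le\tau^2|\Omega|^{1/2}$, and
\item[(b)] for each $i$, $\psi(P_i)=\Omega_i$ and $\psi$ restricts to a
placement for $(P_i,\Omega_i)$.
\end{enumerate}
The block is \emph{terminal} if there are $\tau$ and $\psi$ as above
such that (a) holds, $\psi$ is PL, and $|D\psi^{-1}|\le1$.
\end{definition}

\begin{lemma}[Stopping]\label{stop}
If $Q$ is a square and $\Omega$ is a cell with $|\Omega|\ge C|Q|$, then
$(Q,\Omega)$ is terminal.
\end{lemma}

\begin{lemma}[Cutting]\label{cut}
Let a crosscut divide the polygon $P$ into $P_1,P_2$, and let a cut
divide the cell $\Omega$ into $\Omega_1,\Omega_2$. Suppose that
$0<\tau\le c$ and $w(P_1)+w(P_2)\le\tau^2|\Omega|^{1/2}$. Then
$(P,\Omega)$ splits into two blocks $(P_i,\Omega_i')$, where $\Omega_i'$
is a translate of $(1-\tau)\Omega_i$.
\end{lemma}

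\begin{lemma}[Compressing]\label{compress}
Let $Q$ be a dyadic square with $\theta=\theta(Q)\le c$, and let
$\Omega$ be an axis-parallel rectangle of aspect ratio at most $M/2$
with $|\Omega|\ge m(Q)$. Suppose that
\begin{itemize}
\item $\cP$ is a finite tiling of $Q$ by dyadic squares $R$ with
$\theta(R)\le2\theta$, and
\item the numbers $\rho_R$ satisfy $|\rho_R|\le2\theta^{2\gamma}$ and
$\sum_{R\in\cP}\rho_R|R|=0$.
\end{itemize}
Then $(Q,\Omega)$ splits into blocks $(R,\Omega_R)$, $R\in\cP$, with
\[
\frac{|\Omega_R|}{|R|}\ge
\bigl(1+\rho_R-\theta^{11\gamma/2}\bigr)\frac{|\Omega|}{|Q|}.
\]
\end{lemma}

The loss in Lemma \ref{compress} does not depend on the number of
generations between $Q$ and $\cP$. Its proof uses the next proposition,
which is proved in subsection \ref{sub:compress}.

\begin{proposition}\label{jacobian}
Let $Q$ be a square, let $0<\eta\le c$, and let $\rho$ be a measurable
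function on $Q$ with mean zero and $|\rho|\le2\eta$. Let $\cP$ be a
finite tiling of $Q$ by squares. Then there is a PL homeomorphism
$\Phi:Q\to Q$ with $\Lip(\Phi-\id)\lesssim\eta\log(1/\eta)$ and
\[
|\Phi(R)|\ge\int_R\bigl(1+\rho-C\eta^3\log^4(1/\eta)\bigr)
\qquad\text{for all }R\in\cP.
\]
\end{proposition}

We also use the following observation. Let $\Gamma,\Gamma'$ be polygonal
arcs, with $\Gamma$ possibly unbounded, such that
\begin{equation}\label{arcs}
\cH^1(U\cap\Gamma)<\cH^1(\Gamma')<\infty.
\end{equation}
Then there is a homeomorphism $\Gamma\to\Gamma'$, of either orientation,
with constant speed at least $1$ on $U\cap\Gamma$. It suffices to
integrate a speed which is positive and sufficiently small off $U$, and
a suitable constant on $U$.

\begin{proof}[Proof of Lemma \ref{stop}]
Take $\tau=\frac12$; then (a) holds since $w(Q)\le4\ell(Q)$. Map
$\partial Q$ onto $\partial\Omega^{1/2}$ at constant speed, and extend
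by coning from the centers. By Lemma \ref{cells}(i), the inverse map has
derivative $\lesssim(|Q|/|\Omega|)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cut}]
The set $\partial P_1\cup\partial P_2$ consists of three arcs with
common endpoints. So does the union of $\partial\Omega^\tau$ with the
dilated cut, and these three arcs have length $\gtrsim|\Omega|^{1/2}$.
Thus \eqref{arcs} holds for corresponding arcs. Map them as above,
respecting orientation, and extend by the Schoenflies theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{compress}]
Take $\tau=2\theta^\beta$. Since
$|\Omega|^{1/2}\ge\ell(Q)\theta^{1/2}$, Proposition \ref{grid} gives
(a). Apply Proposition \ref{jacobian} with $\eta=\theta^{2\gamma}$ and
$\rho=\rho_R$ on $R$. Let $T:Q\to\Omega^\tau$ be affine with positive
diagonal derivative, and put $\Omega_R=T\Phi(R)$. For small $\theta$,
the number $\Lip(\Phi-\id)$ is as small as we wish, so each $\Omega_R$
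is a cell. The area bound holds because $\theta^\beta$ and
$\theta^{6\gamma}\log^4(1/\theta)$ are both $o(\theta^{11\gamma/2})$.

The set $\bigcup\partial R$ is the union of those sides of squares of
$\cP$ which are minimal under inclusion. They meet only at endpoints. If
$\Gamma$ is such a side of $R$, then
\[
\cH^1(U\cap\Gamma)\le4\ell(R)(2\theta)^{2/3},\qquad
\cH^1(T\Phi(\Gamma))\gtrsim\ell(R)\theta^{1/2}.
\]
Hence \eqref{arcs} holds for small $\theta$. Reparameterize $T\Phi$ on
each $\Gamma$ accordingly, and extend over each $R$ by the Schoenflies
theorem. This gives $\psi$.
\end{proof}

\subsection{The area budget}
We use three absolute constants: a small $\kappa>0$, a small $\delta>0$,
and a large $\Lambda\ge1$, which is chosen last. For a dyadic square $Q$
and a chain $\cC$, put
\[
b(t)=3t-t^{1+\gamma},\qquad B(Q)=|Q|\,b(\theta(Q)),\qquad
e(\cC)=m(\cC)\sigma(\cC)^\beta.
\]
Regarding $Q$ as a chain with one member, we have
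$e(Q)=|Q|\theta(Q)^{1+\beta}$. Define
\[
A(\cC)=\sum_{Q\in\cC}\bigl(B(Q)+\gamma e(Q)\bigr)+\kappa e(\cC).
\]
For small $\kappa$ we have $2m(\cC)\le A(\cC)\le4m(\cC)$ whenever
$\sigma(\cC)\le128$.

Let $\varphi(t)$ be either $b(t)$ or $b(t)+\gamma t^{1+\beta}$. Then
$\varphi''(t)\le-\frac\gamma2t^{\gamma-1}$ on $(0,1]$. Consequently, for
$t,\theta\in(0,1]$ and $\eta\in[0,1]$,
\begin{equation}\label{concave}
\varphi(t)\le\varphi(\theta)+\varphi'(\theta)(t-\theta)
-c\eta^2\theta^{1+\gamma}\qquad\text{if }|t-\theta|\ge\eta\theta.
\end{equation}
This quadratic gain will pay for all losses of area. In particular,
subdividing a square does not increase the sum in the definition of $A$.

\begin{definition}
An \emph{admissible block} is one of the following:
\begin{enumerate}
\item[(I)] a block $(P_\cC,\Omega)$, with a specified chain $\cC$, such
that $\sigma(\cC)\le128$ and $|\Omega|\ge\Lambda A(\cC)$;
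\item[(II)] a block $(Q,\Omega)$, where $Q$ is a dyadic square, $\Omega$
is an axis-parallel rectangle of aspect ratio at most $M/2$, and
$|\Omega|\ge\Lambda B(Q)$. Its chain is $(Q)$.
\end{enumerate}
It is \emph{dense} if its chain is a single square of density at least
$\delta$.
\end{definition}

The extra area in type (I) is a reserve. It pays for the cuts which are
made until source and target are regular enough for Lemma \ref{compress}
to apply.

\begin{proposition}\label{tree}
For suitable $\kappa,\delta,\Lambda$, every admissible block is the root
of a tree of blocks such that
\begin{enumerate}
\item[(1)] each leaf is terminal, and each other block splits into its
children;
\item[(2)] each compact subset of $U$ meets the polygons of only
finitely many blocks.
\end{enumerate}
\end{proposition}

\begin{proof}
A dense block has $|\Omega|\ge2\Lambda\delta|Q|$, so for large $\Lambda$
it is terminal by Lemma \ref{stop}. These blocks will be the leaves. We
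show that any other admissible block is reduced to admissible blocks by
at most six rounds of splitting. Iteration then gives a tree with
property (1).

\medskip\noindent\textbf{Blocks of type (II).}
Let $\theta=\theta(Q)<\delta$ and $\eta=\theta^{2\gamma}$. Call a dyadic
square $R\subset Q$ \emph{deviant} if $|\theta(R)-\theta|>\eta\theta$.
Consider the maximal dyadic subsquares of $Q$ which have a deviant
child. They cover almost all of $Q$, since the densities of $E$ converge
to $0$ or $1$ almost everywhere. Choose $N$ so that those of generation
at most $N$ cover a proportion $p\ge\frac12$ of $Q$, and call this
family $\cS$. Complete $\cS$ to a tiling $\cP$ of $Q$ by squares of
generation $N$. No $R\in\cP$ is deviant: either $R=Q$, or the parent of
$R$ has no deviant child.

Let $\cC_R$ be the chain of the four children of $R$. Then
$\sigma(\cC_R)=4\theta(R)\le\min\{4,8\theta\}$. Put
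$L(t)=1+(t-\theta)b'(\theta)/b(\theta)$. Apply \eqref{concave} with
$\varphi=b$ to each child. Since
$\eta^2\theta^\gamma=\theta^{5\gamma}$, we obtain
\[
A(\cC_R)\le b(\theta)|R|\bigl(L(\theta(R))
-c_1\theta^{5\gamma}1_\cS(R)+C\theta^\beta\bigr)
\]
for an absolute $c_1\in(0,1)$. Define
\[
\rho_R=L(\theta(R))-1-c_1\theta^{5\gamma}\bigl(1_\cS(R)-p\bigr).
\]
Then $\sum\rho_R|R|=0$. Also $|\rho_R|\le2\eta$, because
$0\le\theta b'(\theta)\le b(\theta)$. Lemma \ref{compress} splits our
block into blocks $(R,\Omega_R)$ with
\[
\Lambda^{-1}|\Omega_R|-A(\cC_R)\ge b(\theta)|R|
\bigl(\tfrac12c_1\theta^{5\gamma}-\theta^{11\gamma/2}-C\theta^\beta\bigr).
\]
As $5\gamma<\beta$, the right side is positive if $\delta$ is small,
independently of $\Lambda$. With the chains $\cC_R$, the new blocks are
admissible of type (I).

\medskip\noindent\textbf{Blocks of type (I).}
Write $m=m(\cC)$. Call a member $Q$ of $\cC$ \emph{heavy} if
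$m(Q)>(1-10^{-4})m$. Call it \emph{even} if its $64$ subsquares
$Q_1,\dots,Q_{64}$ of side $\ell(Q)/8$, listed in order, all satisfy
$|\theta(Q_i)-\theta(Q)|\le\theta(Q)/100$.

If $Q$ is heavy, let $\cC'$ be the chain obtained by replacing $Q$ with
the $Q_i$. Then $\sigma(\cC')\le\max\{\sigma(\cC),128\,\theta(Q)\}$, so
\begin{equation}\label{refine}
\sigma(\cC')\le128,\qquad e(\cC')\le e(\cC)+4e(Q).
\end{equation}
If $Q$ is heavy but not even, \eqref{concave} shows that this
replacement decreases the sum in $A$ by at least
$c|Q|\theta(Q)^{1+\gamma}\ge c\,e(Q)$. For small $\kappa$ it follows
that $A(\cC')\le A(\cC)$, and we replace $\cC$ by $\cC'$. This can
happen only finitely often, since a heavy square has area at least
$m/2$. Two cases remain. In each we define subchains $\cC_i$ of a chain
$\cC'$, and numbers $A_i$, so that
\begin{equation}\label{surplus}
A(\cC)-\sum_iA_i\ge c\kappa\,e(\cC').
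\end{equation}

\smallskip\noindent\emph{Case 1: no member is heavy.}
Put $\cC'=\cC$. Choose a member such that its predecessors, and also its
successors, have total mass at most $m/2$. One of these two groups has
mass at least $10^{-4}m/2$. Separating it from the rest gives subchains
$\cC_1,\cC_2$, each of mass at most $(1-10^{-4}/2)m$. Put
$A_i=A(\cC_i)$. Then
\[
e(\cC_1)+e(\cC_2)\le(1-10^{-4}/2)^\beta e(\cC),
\]
which gives \eqref{surplus}. The numbers $t_i=A_i/(A_1+A_2)$ are at
least $10^{-5}$.

\smallskip\noindent\emph{Case 2: a member $Q$ is heavy and even.}
Take $\cC'$ as in \eqref{refine}. Let $\cC_1$ consist of $Q_1$ and its
predecessors, let $\cC_{64}$ consist of $Q_{64}$ and its successors, and
let $\cC_i=(Q_i)$ otherwise. With $J$ as in Lemma \ref{cells}, put
$A_i=B(Q_i)$ for $i\in J$ and $A_i=A(\cC_i)$ for $i\notin J$. Evenness
gives $\sum_{i\in J}e(Q_i)\ge e(Q)/3$. Each $\cC_i$ has mass at most
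$m/2$, so $\sum e(\cC_i)\le2^{-\beta}e(\cC')$. By concavity and
\eqref{refine},
\[
A(\cC)-\sum_iA_i\ge\Bigl(\frac\gamma3-4\kappa\Bigr)e(Q)
+\kappa(1-2^{-\beta})e(\cC').
\]
This gives \eqref{surplus} for small $\kappa$.

Let $B_0=B(Q)/64$. Since $b(t)$ increases and $b(t)/t$ decreases,
$B(Q_i)\in[0.99B_0,1.01B_0]$. The terms $B$ coming from outside $Q$
total at most $0.01B_0$. For small $\kappa$, the terms involving $e$ in
any $A_i$ total at most $0.02B_0$. Hence the numbers
$t_i=A_i/\sum_jA_j$ lie in $[0.9/64,1.1/64]$.

\smallskip
In either case Lemma \ref{cells} divides $\Omega$ into cells of areas
$t_i|\Omega|$ in at most six rounds of cuts. Divide $\cC'$ in the
corresponding way; by Lemma \ref{chains} each division is along a
crosscut. All cells which occur have area $\gtrsim\Lambda m$. By
\eqref{wire}, all polygons which occur have
$w\lesssim m^{1/2}\sigma(\cC')^{1/6}$. For large $\Lambda$ we can
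therefore apply Lemma \ref{cut} at every cut, with
\[
\tau=C\Lambda^{-1/4}\sigma(\cC')^\beta.
\]
Each application dilates the cells, and the cuts still to be made in
them, by $1-\tau$. We arrive at blocks $(P_{\cC_i},\Omega_i')$ with
$|\Omega_i'|\ge(1-12\tau)t_i\Lambda A(\cC)$. Now
\[
12\tau A(\cC)\le48\tau m=48C\Lambda^{-1/4}e(\cC').
\]
For large $\Lambda$, \eqref{surplus} gives
$(1-12\tau)A(\cC)\ge\sum A_j$, and so $|\Omega_i'|\ge\Lambda A_i$. The
new blocks are admissible: those with $i\in J$ in Case 2 are of type
(II), and all others are of type (I).

\medskip\noindent\textbf{Local finiteness.}
Suppose that (2) fails for a compact set $K\subset U$. By K\"onig's
lemma there is an infinite branch all of whose polygons meet $K$. A step
of type (II) is followed by a step of type (I), and the latter reduces
the mass by a fixed factor. So the mass tends to zero along the branch.

Choose $k$ so that all squares of $\cD_k$ which meet $K$ lie in $U$,
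together with their neighbors. A polygon $P_\cC$ of mass less than
$4^{-k}$ contains none of these squares. If it meets $K$, it therefore
lies in the union of three consecutive ones, and so in $U$.

From then on all densities on the branch equal $1$. Every square is
even, and every admissible block is of type (I) with at least two
members, since otherwise it would be a leaf. The number $\ell(\cC)$ does
not decrease in Case 1. Nor does it decrease in Case 2, since any member
other than the heavy square $Q$ has area less than $|Q|/64$. Thus
$m(\cC)\ge\ell(\cC)^2$ is bounded away from zero, a contradiction.
\end{proof}

\section{Construction of the embedding}\label{sec:embed}

\subsection{Bending curve families}
Two placements of the same set can be joined by a family of disjoint
curves. The curves first spread apart, then travel around the inner
cell, and then draw together again.

\begin{lemma}[Bending]\label{bend}
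Let $(P,\Omega)$ be a block, let $0<\tau\le\frac12$, and suppose that
$w(P)\le\tau^2|\Omega|^{1/2}$. Put $I=U\cap\partial P$. Let $\phi$ and
$\psi$ be placements for $(P,\Omega)$ and $(P,\Omega^\tau)$. Then there
is a PL embedding $H:I\times[0,1]\to\Omega$ such that
\begin{itemize}
\item $H(\cdot,0)=\phi$ and $H(\cdot,1)=\psi$,
\item $H(I\times(0,1))$ lies in the interior of
$\Omega\setminus\Omega^\tau$, and
\item $|D(\pi\circ H^{-1})|\lesssim1$, where $\pi(x,t)=x$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $I\ne\emptyset$. Let
$L=\cH^1(\partial\Omega)\ge|\Omega|^{1/2}$. The ring between
$\partial\Omega$ and $\partial\Omega^\tau$ is a union of trapezoids, one
for each edge. Dividing each by a diagonal gives a PL homeomorphism onto
the ring from the cylinder $(\R/L\Z)\times[0,\tau L]$, with speed $1$ on
the outer boundary and $1-\tau$ on the inner one. By Lemma
\ref{cells}(i), this map and its inverse have derivatives $\lesssim1$.
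So we may work in the cylinder.

Lift $\phi$ and $\psi$ to increasing real functions $\alpha_0$ and
$\alpha_4$ on the preimage of $I$ in the universal cover of
$\partial P$. They increase by $L$ in one turn, and their derivatives
are at least $1$. Let $\alpha_2$ be a primitive of $(L/w(P))1_I$. It too
increases by $L$ in one turn, and $\alpha_2'\ge\tau^{-2}$ on $I$.
Normalize the three functions to take values in $[0,L)$ at a base point.
Any two then differ by at most $2L$. Put
\[
\alpha_1=(1-\tau)\alpha_0+\tau\alpha_2,\qquad
\alpha_3=(1-\tau)\alpha_4+\tau\alpha_2.
\]
All five functions are strictly increasing on the preimage of $I$.

Subdivide $I$ into segments on which all $\alpha_i$ are affine. Set
$H(x,i/4)=(\alpha_i(x),i\tau L/4)$. Divide each of the resulting
rectangles in $I\times[0,1]$ by a diagonal, and extend affinely. Each
rectangle is mapped onto a trapezoid, and monotonicity shows that $H$
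descends to an embedding in the cylinder.

Each image triangle has a horizontal side, along which $\pi\circ H^{-1}$
has speed $1/\alpha_i'$ for some $i$. It has another side, along which
$\pi\circ H^{-1}$ is constant. If $q$ is the ratio of the horizontal to
the vertical extent of the latter side, then
$|D(\pi\circ H^{-1})|\le(1+q)/\alpha_i'$. In the first and last layers,
$q\le8$ and $\alpha_i'\ge1$. In the two middle layers, $q\le8/\tau$ and
$\alpha_i'\ge1/\tau$. In all cases the bound is at most $9$.
\end{proof}

Next we make room for these curves in the source. Keep the above
notation, put $W=U\cap P$, and form $W^+$ by attaching $I\times[0,1]$ to
$W$ through $(x,1)\sim x$. Let $d(x)=\dist(x,\R^2\setminus U)$. This
function is bounded, since $U$ has finite area.

\begin{lemma}\label{collar}
For each $\eps>0$ there is a PL homeomorphism $h:W^+\to W$ such that
\begin{itemize}
\item $h(x,0)=x$ for $x\in I$,
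\item $|Dh|\le1+\eps$ and $|h(x)-x|\le\eps\,d(x)$ on $W$, and
\item $|D(h\circ H^{-1})|\lesssim1$ on the image of $H$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a locally finite triangulation of $W$. Move each vertex on $I$ a
small distance into $P$, along the bisector of the interior angle. Fix
the other vertices and extend affinely. This defines $h$ on $W$. For
each edge $[x,y]\subset I$, map $[x,y]\times[0,1]$ onto the thin convex
quadrilateral with vertices $x,y,h(y),h(x)$, affinely on two triangles.

As the displacements tend to zero, $h$ converges with its derivative, on
each triangle, to the identity or to $\pi$. Each triangle therefore
imposes a smallness condition on finitely many displacements, and each
vertex is subject to finitely many such conditions. Thus the estimates
can all be met. For small displacements all triangles are mapped with
positive orientation, and $h$ is properly homotopic, relative to the
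boundary, to the map which collapses the collar. By degree it is a
homeomorphism onto $W$.
\end{proof}

\subsection{Verification of the expanding property}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $k$ with $4^{-k}\ge|E|$, and divide $\cD_k$ into two half-lines
$\cC^+$ and $\cC^-$. These chains have $\sigma\le1$. Their polygons meet
in a polygonal line $\Gamma$, and
$\cH^1(U\cap\Gamma)\lesssim|E|^{1/2}$ by \eqref{wire}. Take two squares
$\Omega^\pm$ with a common side, each of area $C|E|$. For large $C$ the
blocks $(P_{\cC^\pm},\Omega^\pm)$ are admissible, and \eqref{arcs} gives
a map of $\Gamma$ onto the open common side which restricts to a
placement for both.

Apply Proposition \ref{tree} to these two blocks. Denote the blocks of
the two trees by $(P_v,\Omega_v)$, and let $\tau_v,\psi_v$ be as in
Definition \ref{block}. Put $W_v=U\cap P_v$ and
$I_v=U\cap\partial P_v$. Every block has a placement $\phi_v$: at a root
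it has just been chosen, and at a child of $u$ it is the restriction of
$\psi_u$. Lemma \ref{bend}, applied to $\phi_v$ and $\psi_v|_{I_v}$,
gives $H_v$. Lemma \ref{collar} gives $h_v$, where we take
$\eps=2^{-n-2}$ if $v$ has depth $n$. Note that
$\prod_{n\ge0}(1+2^{-n-2})<2$.

We define maps $f_v:W_v\to\Omega_v$ by the recursion
\[
f_v(h_v(z))=
\begin{cases}
H_v(z)&\text{if }z\in I_v\times[0,1],\\
f_{v'}(z)&\text{if $z\in W_{v'}$ and $v'$ is a child of $v$},\\
\psi_v(z)&\text{if $z\in W_v$ and $v$ is a leaf}.
\end{cases}
\]
Starting from a point $x$, the recursion visits points obtained from $x$
by successive maps $h_v^{-1}$. They stay within a bounded distance of
$x$, and satisfy $d\ge d(x)/2$. As $x$ ranges over a compact subset of
$U$, they therefore remain in a compact subset of $U$. By Proposition
\ref{tree}(2), the recursion ends after a bounded number of steps and
involves finitely many blocks.

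We have $f_v=\phi_v$ on $I_v$, so the alternatives agree wherever they
overlap. Hence $f_v$ is well defined, continuous and PL. Only points of
$I_v$ are sent to $\partial\Omega_v$. The cells of the children of $v$
tile $\Omega_v^{\tau_v}$, and their placements are restrictions of the
single injective map $\psi_v$. The open strips of $H_v$ lie outside
$\Omega_v^{\tau_v}$. Induction on the number of steps needed for two
given points now shows that $f_v$ is injective.

The maps at the two roots agree on $U\cap\Gamma$. Together they form an
injective PL map $f:U\to\Omega^+\cup\Omega^-$, which is an open
embedding by invariance of domain. On each sufficiently small triangle,
$f^{-1}$ has one of the forms
\[
h_{v_0}\circ\dots\circ h_{v_{n-1}}\circ(h_{v_n}\circ H_{v_n}^{-1}),
\qquad
h_{v_0}\circ\dots\circ h_{v_n}\circ\psi_{v_n}^{-1},
\]
where $v_0,\dots,v_n$ is a path from a root, ending at a leaf in the
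second case. Each factor $h_{v_j}$ outside the parentheses is evaluated
on $W_{v_j}$, so these factors together contribute at most $2$ to the
derivative. Thus $|Df^{-1}|\lesssim1$.

The image of $f$ has diameter $\lesssim|E|^{1/2}\lesssim|U|^{1/2}$.
Lemma \ref{smooth} and a dilation by an absolute constant complete the
proof, apart from Proposition \ref{jacobian}.
\end{proof}

\subsection{Redistributing area: the proof of Proposition
\ref{jacobian}}\label{sub:compress}
A bounded density need not be the Jacobian of a bi-Lipschitz map, as
Burago--Kleiner \cite{BK} and McMullen \cite{McM} showed. The
corresponding inequality can be solved when there is some area to spare
\cite{FK}. We need a quantitative statement, which we derive from a
linear one. The argument combines duality with a use of positivity and
weak type estimates that is modeled on De Philippis and Rindler
\cite{DR}.

\begin{lemma}\label{linear}
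Let $\T=(\R/2\Z)^2$ and $0<s\le\frac12$. If $\rho$ has mean zero on $\T$
and $|\rho|\le1$, then there is a Lipschitz map $u:\T\to\R^2$ with
$\dv u\ge\rho-s$ almost everywhere and $|Du|\lesssim\log(1/s)$.
\end{lemma}

\begin{proof}
By mollification and weak compactness we may assume that $\rho$ is
smooth. Normalize the area of $\T$ to be $1$. Suppose that no smooth $u$
with $|Du|\le L$ satisfies $\dv u>\rho-s$ everywhere. Separate the
convex set of these divergences from the open convex set
$\{\varphi>\rho-s\}$ in $C(\T)$. This gives a probability measure $\nu$
such that
\[
\int\dv u\,d\nu\le\alpha:=\int\rho\,d\nu-s
\qquad\text{whenever }|Du|\le L.
\]
In particular $\alpha\ge0$. By the Hahn--Banach theorem there are
measures $\mu_{ij}$, of total variation $\lesssim\alpha/L$, with
$\int\dv u\,d\nu=\sum\int\partial_ju^i\,d\mu_{ij}$ for all smooth $u$.
Testing with gradients gives
$\Delta\nu=\sum\partial_i\partial_j\mu_{ij}$.

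Let $\nu_r$ be a mollification of $\nu$. The operators
$\Delta^{-1}\partial_i\partial_j$ map $L^1(\T)$ to weak $L^1(\T)$, by
the Calder\'on--Zygmund theorem \cite{CZ}. Hence
$|\{|\nu_r-1|>t\}|\lesssim\alpha/(Lt)$. Since $\nu_r\ge0$ has mean $1$,
\[
\|\nu_r-1\|_1=2\int_0^1|\{1-\nu_r>t\}|\,dt
\le\frac s2+\frac{C\alpha}L\log\frac4s.
\]
Take $L=C\log(4/s)$. Then
$\alpha+s=\lim_{r\to0}\int\rho\,(\nu_r-1)\le s/2+\alpha$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jacobian}]
We may assume that $Q=[0,1]^2$. Extend $\rho$ to $\T$ so that it is even
in each variable. For such data, a solution $u$ in Lemma \ref{linear}
may be replaced by the average of $Su(Sx)$ over the four matrices
$S=\operatorname{diag}(\pm1,\pm1)$. Its $i$th component then vanishes
when $x_i\in\Z$, and $\det Du$ is even in each variable.

Put $\lambda=\log(1/\eta)$. We apply the lemma twice, after scaling,
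with $s=\eta^2$. First we find $u_1$ with
\[
\dv u_1\ge\rho-2\eta^3,\qquad|Du_1|\lesssim\eta\lambda.
\]
The function $\det Du_1$ has mean zero and is $O(\eta^2\lambda^2)$. So
there is $u_2$ with
\[
\dv u_2\ge-\det Du_1-C\eta^4\lambda^2,\qquad
|Du_2|\lesssim\eta^2\lambda^3.
\]
For small $\eta$, the sum $u=u_1+u_2$ satisfies
$|Du|\lesssim\eta\lambda$ and
\[
\det D(\id+u)=1+\dv u+\det Du\ge1+\rho-C\eta^3\lambda^4.
\]
As $\Lip u<1$, the map $\id+u$ is a bi-Lipschitz homeomorphism of the
plane. It fixes the corners of $Q$ and preserves the lines containing
its sides, so it maps $Q$ onto itself.

Interpolate $u$ on a regular triangulation of $Q$ by isosceles right
triangles. This at most doubles the Lipschitz constant and preserves the
boundary conditions. As the mesh tends to zero, the resulting PL
homeomorphisms converge uniformly to $\id+u$, so the areas of the images
of the finitely many $R\in\cP$ converge. A sufficiently fine mesh gives
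$\Phi$, after doubling $C$.
\end{proof}

\section{Null sets and grid minors}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{corA}]
A compact null set has open neighborhoods of arbitrarily small area, to
which Theorem \ref{main} applies. Conversely, expanding embeddings do
not decrease area. Finally, $|S_\ba|=\prod(1-a_j^2)$ vanishes exactly
when $\ba\notin\ell^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Regard the subgraph $G$ as a subset of the plane, and let $U$ be its
open $\frac14$-neighborhood. Then $|U|\lesssim N$. Let $f$ be given by
Theorem \ref{main}. If $x\in G$, any segment of length less than
$\frac14$ starting at $f(x)$ lifts to a curve of no greater length
starting at $x$. Hence $|f(x)-f(y)|\ge\min\{|x-y|,\frac14\}$ for
$x,y\in G$.

For an edge $e$ let $T_e$ be its middle third. For a vertex $v$ let
$T_v$ be the union of $v$ with the adjacent thirds of its edges. Any two
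of these sets are at least $\frac13$ apart, unless they belong to an
incident vertex and edge. Let $B_v$ and $B_e$ be the sets of corners of
the closed squares of the lattice $\frac1{20}\Z^2$ which meet $f(T_v)$
and $f(T_e)$, respectively. These sets are connected in that lattice.
Since $2\sqrt2/20<\frac14$, two of them meet exactly when they belong to
an incident vertex and edge. Contract each $B_v$, and use a path in
$B_e$ for each edge $e$. This exhibits $G$ as a minor of a square grid
of side $O(\sqrt N)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly, Bi-Lipschitz
expansion of measurable sets, arXiv:1411.5673.

\bibitem{Bis} C. J. Bishop, An $A_1$ weight not comparable with any
quasiconformal Jacobian, \emph{Contemp. Math.} 432 (2007), 7--18.

\bibitem{BK} D. Burago and B. Kleiner, Separated nets in Euclidean space
and Jacobians of biLipschitz maps, \emph{Geom. Funct. Anal.} 8 (1998),
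273--282.

\bibitem{CZ} A. P. Calder\'on and A. Zygmund, Singular integrals and
periodic functions, \emph{Studia Math.} 14 (1954), 249--271.

\bibitem{Chr} M. Christ, Weak type $(1,1)$ bounds for rough operators,
\emph{Ann. of Math.} 128 (1988), 19--42.

\bibitem{DR} G. De Philippis and F. Rindler, On the structure of
$\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184
(2016), 1017--1039.

\bibitem{FK} J. Fischer and O. Kneuss, Bi-Sobolev solutions to the
prescribed Jacobian inequality in the plane with $L^p$ data,
arXiv:1408.1587.

\bibitem{Gas} A. G\'asp\'ar, Solution of Laczkovich's Lipschitz mapping
problem, arXiv:2610.38834.

\bibitem{GA} P. Glynn-Adey, \emph{Width, Ricci curvature, and bisecting
surfaces}, Ph.D. thesis, University of Toronto, 2016.

\bibitem{Guth1} L. Guth, The width-volume inequality, \emph{Geom. Funct.
Anal.} 17 (2007), 1139--1179.

\bibitem{Guth2} L. Guth, Recent progress in quantitative topology,
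\emph{Surv. Differ. Geom.} 22 (2017), 191--216.

\bibitem{Lei} C. E. Leiserson, Area-efficient graph layouts (for VLSI),
\emph{Proc. 21st IEEE Symposium on Foundations of Computer Science}
(1980), 270--281.

\bibitem{MTW} J. M. Mackay, J. T. Tyson and K. Wildrick, Modulus and
Poincar\'e inequalities on non-self-similar Sierpi\'nski carpets,
\emph{Geom. Funct. Anal.} 23 (2013), 985--1034.

\bibitem{Mat} J. Matou\v sek, On Lipschitz mappings onto a square, in
\emph{The Mathematics of Paul Erd\H os II}, Springer, 1997, 303--309.

\bibitem{McM} C. T. McMullen, Lipschitz maps and nets in Euclidean
space, \emph{Geom. Funct. Anal.} 8 (1998), 304--314.

\bibitem{MP} C. Mora-Corral and A. Pratelli, Approximation of piecewise
affine homeomorphisms by diffeomorphisms, \emph{J. Geom. Anal.} 24
(2014), 1398--1424.

\bibitem{NTV} F. Nazarov, S. Treil and A. Volberg, The $Tb$-theorem on
non-homogeneous spaces, \emph{Acta Math.} 190 (2003), 151--239.

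\bibitem{Val} L. G. Valiant, Universality considerations in VLSI
circuits, \emph{IEEE Trans. Comput.} 30 (1981), 135--140.

\end{thebibliography}
\end{document}
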